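\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}

\title{Nearly Tight Approximations for Vector Bin Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider {\sc $d$-Dimensional Vector Bin Packing} ($d$VBP) for fixed $d$. For $d\geq 4$, the best known asymptotic approximation ratio is $1+\ln d-\chi(d)+\eps$, due to Kulik, Mnich and Shachnai (FOCS 2023), where $\chi(d)$ tends to $0$ faster than exponentially. The best known hardness is $c\ln d$ for some constant $c>0$, due to Sandeep (FOCS 2021).

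We give a randomized asymptotic $(H_d+\eps)$-approximation, where $H_d$ is the $d$-th harmonic number. This improves the known ratios for every $d\geq 3$. For large $d$ we obtain the ratio $\ln d-\frac15\ln\ln\ln d$, the first of the form $\ln d-\omega(1)$. We also prove that a ratio of $\ln d-O(\ln\ln d)$ is NP-hard to achieve. Hence the optimal ratio is $(1-o(1))\ln d$, unless $\mathsf{RP}=\mathsf{NP}$.

The algorithm for large $d$ rests on a new bound for unweighted {\sc $k$-Set Cover}: sampling interleaved with greedy steps rounds the standard LP within a factor of $\ln k-\frac15\ln\ln\ln k$.
\end{abstract}

\section{Introduction}

{\sc Vector Bin Packing} models the assignment of jobs to identical machines that offer several resources. An instance of $d$VBP consists of a finite set $I$ of items and volumes $v:I\to(0,1]^d$. Write $v(S)=\sum_{i\in S}v(i)$, and call $C\subseteq I$ a \emph{configuration} if $v(C)\le\one=(1,\dots,1)$. The task is to cover $I$ by as few configurations (bins) as possible. We write $\OPT(S)$ for the least number of bins that hold $S\subseteq I$, and $\OPT=\OPT(I)$. The dimension $d$ is a constant throughout.

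A polynomial-time algorithm is an \emph{asymptotic $\alpha$-approximation} if it uses at most $\alpha\OPT+o(\OPT)$ bins. A \emph{randomized} one must meet this bound with constant probability. We bound the expected number of bins. By Markov's inequality and repetition, this gives the same ratio with high probability, up to an arbitrarily small loss.

Bansal, Caprara and Sviridenko~\cite{BCS} achieved the ratio $1+\ln d+\eps$. Kulik, Mnich and Shachnai~\cite{KMS} lowered it by
\[
\chi(d)=\Big(\tfrac12\ln d+\tfrac1{\sqrt d}-1\Big)\big(1-d^{-1/(2d)}\big)^d\le \tfrac12\ln d\cdot\Big(\frac{\ln d}{2d}\Big)^d,
\]
which is less than $0.004$ for all $d\ge3$. Sandeep~\cite{San} showed that some ratio $c\ln d$ with $c>0$ is NP-hard to achieve. These results leave the leading constant undetermined.

\subsection{Our Contribution}

Let $H_d=1+\frac12+\dots+\frac1d$. Our first result holds in every dimension.

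\begin{thm}\label{thm:harmonic}
For all $d\in\mathbb N$ and $\eps>0$, $d$VBP has a randomized asymptotic $(H_d+\eps)$-approximation.
\end{thm}

The gain over $1+\ln d$ is more than $0.26$ for $d\geq3$ and tends to $0.422\ldots$ as $d$ grows. A second algorithm makes the gain unbounded.

\begin{thm}\label{thm:large}
For all sufficiently large $d$, $d$VBP has a randomized asymptotic $\big(\ln d-\frac15\ln\ln\ln d\big)$-approximation.
\end{thm}

Only the lower-order term of this ratio can be improved.

\begin{thm}\label{thm:hard}
There is an absolute constant $c_0$ such that, for all sufficiently large $d$, $d$VBP has no asymptotic $(\ln d-c_0\ln\ln d)$-approximation unless $\mathsf P=\mathsf{NP}$, and no randomized one unless $\mathsf{RP}=\mathsf{NP}$.
\end{thm}

Theorem~\ref{thm:large} is derived from a result on unweighted {\sc $k$-Set Cover}, the case of {\sc Set Cover} in which all sets have at most $k$ elements.

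\begin{thm}\label{thm:setcover}
For all sufficiently large $k$, a fractional solution of value $z$ for unweighted {\sc $k$-Set Cover} can be rounded in randomized polynomial time to a cover of expected size at most $\big(\ln k-\frac15\ln\ln\ln k\big)z$.
\end{thm}

Table~\ref{tab} compares the bounds. We do not improve the ratio $\frac43+\eps$ of~\cite{KMS} for $d=2$, and we do not determine the second-order term for large $d$.

\begin{table}[h]
\centering
\begin{tabular}{lccccc}
\toprule
Reference & $d=2$ & $d=3$ & $d=4$ & large $d$ & hardness, large $d$\\
\midrule
\cite{BCS} & $1.6932$ & $2.0987$ & $2.3863$ & $1+\ln d$ & \\
\cite{BEK} & $3/2$ & $2$ & $5/2$ & $(d+1)/2$ & \\
\cite{San} & & & & & $c\ln d$\\
\cite{KMS} & $4/3$ & $2.0981$ & $2.3862$ & $1+\ln d-\chi(d)$ & \\
\midrule
This paper & $3/2$ & $11/6$ & $25/12$ & $\ln d-\frac15\ln\ln\ln d$ & $\ln d-O(\ln\ln d)$\\
\bottomrule
\end{tabular}
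\caption{Asymptotic ratios for $d$VBP, with the additive $\eps$ omitted.}\label{tab}
\end{table}

\subsection{Related Work}

Fernandez de la Vega and Lueker~\cite{FL} introduced linear grouping and obtained the ratio $d+\eps$. Chekuri and Khanna~\cite{CK} gave the first ratio logarithmic in $d$. The algorithm of~\cite{BCS} samples from the configuration LP once and packs the remaining items by another method. Bansal, Eli\'a\v{s} and Khan~\cite{BEK} obtained $\frac{d+1}2+\eps$ by rounding items in bins that have spare room in $d-1$ coordinates. They also claimed the ratio $1.5+\ln\frac{d+1}2+\eps$, but a flaw in that proof is described in~\cite{KMS}. The ratio $H_d$ is below this claimed bound as well. The algorithm of~\cite{KMS} alternates between solving the LP and sampling from it; the method was later applied to multiple knapsack~\cite{DKS}. Ray~\cite{Ray} ruled out an asymptotic approximation scheme for $d=2$, assuming $\mathsf P\ne\mathsf{NP}$.

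For unweighted {\sc $k$-Set Cover}, the greedy algorithm is within $H_k$ of the LP value~\cite{Lov}. Relative to the integral optimum, Duh and F\"urer~\cite{DF} achieved $H_k-\frac12$, and the best ratio we know of is about $H_k-0.6402$ for large $k$, due to F\"urer and Yu~\cite{FY}. Berger and Holzman~\cite{BH} recently gave a sharp bound on the integrality gap for $k=3$. Savings that grow with $k$ were known under further assumptions, for example when the whole ground set has $k$ elements~\cite{Sla}, or when codegrees are very small and the nibble method applies~\cite{ABKV}. Theorem~\ref{thm:setcover} needs no such assumption. Trevisan~\cite{Tre}, building on Feige~\cite{Fei}, proved hardness of $\ln k-O(\ln\ln k)$.

\subsection{The Algorithms}

Let $\cC$ be the set of configurations. For $U\subseteq I$, the configuration LP is
\[
\LP(U):\qquad \min\ \|x\|=\sum_{C\in\cC}x_C\quad\text{s.t.}\quad \sum_{C\ni i}x_C=\one_{i\in U}\ \ (i\in I),\qquad x\ge0 .
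\]
For fixed $d$ and $\delta>0$, a $(1+\delta)$-approximate solution can be computed in polynomial time~\cite{BCS}. We assume $x_\emptyset=0$. To \emph{sample from $x$} means to choose $C$ with probability $x_C/\|x\|$.

Algorithm~\ref{alg:one} proves Theorem~\ref{thm:harmonic}. It is the iterative rounding of~\cite{KMS} with one sample per iteration, a variant mentioned there but not analyzed. Each iteration removes at least one item.

\begin{algorithm}[h]
\DontPrintSemicolon
$U\leftarrow I$\;
\While{$U\notin\cC$}{
Compute a $(1+\delta)$-approximate solution $x$ of $\LP(U)$.\;
Sample $C$ from $x$, open a bin for $C$, and set $U\leftarrow U\setminus C$.\;
}
Open a last bin for $U$.\;
\caption{\textsf{Single-Sample Rounding}, with parameter $\delta\in(0,\frac14]$}\label{alg:one}
\end{algorithm}

Algorithm~\ref{alg:cap} proves Theorem~\ref{thm:setcover}. Its input is a family $\cF$ of subsets of a ground set $E$, each of size at most $k$, where repeated sets are allowed. It also receives $x\in\mathbb R_{\ge0}^\cF$ with
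\begin{equation}\label{eq:exact}
\sum_{S\ni e}x_S=1\quad\text{for all }e\in E,\qquad z=\|x\| .
\end{equation}
Any fractional cover can be put in this form with the same value: for each over-covered element, move the excess weight to copies of sets from which that element is deleted. Selecting a set removes its elements from $U$. We ignore the negligible error of simulating a Poisson variable with random bits.

\begin{algorithm}[h]
\DontPrintSemicolon
$U\leftarrow E$ and $L\leftarrow\lceil(\ln\ln k)^{2/9}\rceil$\;
\For{$\ell=k,k-1,\dots,L+1$}{
While some $S\in\cF$ has $|S\cap U|=\ell$, select the first such $S$ (a \emph{cap step}).\;
Draw a Poisson number of mean $z\ln\frac{\ell}{\ell-1}$, and select that many independent samples from $x$.\;
}
Cover $U$ by the greedy algorithm.\;
\caption{\textsf{Sample\&Cap}}\label{alg:cap}
\end{algorithm}

Call an item \emph{huge} if one of its coordinates exceeds $\frac12$. A configuration holds at most $d$ huge items, so covering them is an instance of {\sc $d$-Set Cover}. Algorithm~\ref{alg:vbp} uses this to prove Theorem~\ref{thm:large}.

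\begin{algorithm}[h]
\DontPrintSemicolon
Compute a $(1+1/d)$-approximate solution $x$ of $\LP(I)$.\;
Let $E$ be the set of huge items. Run Algorithm~\ref{alg:cap} with $k=d$ on the sets $C\cap E$, weighted by $x_C$, for $C$ in the support of $x$. Whenever $C\cap E$ is selected, open a bin for all of $C$.\;
Pack the remaining items by Algorithm~\ref{alg:one}.\;
\caption{\textsf{Cap\&Round}}\label{alg:vbp}
\end{algorithm}

\subsection{Technical Contribution}

For Theorem~\ref{thm:harmonic}, we use the arranged solutions and weight vectors of~\cite{KMS}, with the rounding of~\cite{BEK}, which needs slack in only $d-1$ coordinates. The obstacle to this combination is that small items may fill a tiny gap in the last coordinate, and then their weight is not concentrated. This is the flaw in~\cite{BEK}, and~\cite{KMS} overcome it only for $d=2$. We remove the few configurations that carry large weight, which works for every $d$. A potential function then shows that each optimal bin is no more costly than $d$ independently covered items. Harmonic numbers arise similarly in the Steiner tree rounding of Byrka et al.~\cite{BGRS}.

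For Theorem~\ref{thm:setcover}, suppose that sampling has left about $L$ uncovered elements per set. Some sets then have far more than $L$, by chance. We show that these sets fractionally cover nearly all remaining elements. As in nibble arguments, this requires small codegrees. We do not assume them: the cap steps bound the total variance of the set sizes, and this forces a time at which few pairs of large codegree remain.

For Theorem~\ref{thm:hard}, we follow Sandeep's plan~\cite{San} of embedding a set system into vectors. His embedding uses $k^{O(1)}$ coordinates for sets of size $k$. Ours uses $k\cdot\mathrm{polylog}(k)$ when frequencies are polylogarithmic. We apply it to a version of the reduction of~\cite{Fei,Tre} in which sets also have small intersections.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the probabilistic setting. Section~\ref{sec:harmonic} proves Theorem~\ref{thm:harmonic}, Section~\ref{sec:large} proves Theorems~\ref{thm:large} and~\ref{thm:setcover}, and Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Section~\ref{sec:disc} lists open questions.

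\section{Preliminaries}\label{sec:prelim}

\subsection{Probability Space}

We analyze sampling in continuous time. Each set $C$ \emph{rings} at a rate $x_C$, which may depend on the current state. A ring removes the elements of $C$ from the uncovered set. We write $U_s$ for the uncovered set at time $s$.

Let $F$ be a function of the time and the state, continuously differentiable in the time, and let $F^C$ be its value just after a ring of $C$. The \emph{drift} of $F$ is $\partial_sF+\sum_Cx_C(F^C-F)$. The state spaces here are finite. By Dynkin's formula, $F(s)-F(0)$ is the integral of the drift plus a martingale $M(s)$, and
\begin{equation}\label{eq:qv}
\E M(s)^2=\E\int_0^s\sum_Cx_C(F^C-F)^2 .
\end{equation}

A process on a $d$VBP instance is \emph{fair} if $U_0=I$ and, in each state $U$, its rates satisfy $\|x\|\le2\OPT$ and $\sum_{C\ni i}x_C=1$ for all $i\in U$. In a fair process, $\Pr(i\in U_s)=e^{-s}$ for every item $i$.

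\subsection{First-Fit and Greedy}

Let $\vol(S)=\sum_{t=1}^dv_t(S)$, so that $\vol(I)\le d\cdot\OPT$. First-Fit, applied to the sizes $\max_tv_t(i)$, leaves at most one bin at most half full. Hence
\begin{equation}\label{eq:ff}
\OPT(S)\le2\vol(S)+1 .
\end{equation}

\begin{lemma}[\cite{Lov}]\label{lem:greedy}
If all sets have at most $L$ elements, then the greedy cover is at most $H_L$ times as large as the value of any fractional cover.
\end{lemma}

\section{Asymptotic $(H_d+\eps)$-Approximation for $d$VBP}\label{sec:harmonic}

Let $\delta\in(0,\frac14]$. A configuration $R$ has \emph{$\delta$-slack} if $v_t(R)\le1-\delta$ for $t=2,\dots,d$. Nothing further is required of the first coordinate.

\begin{defn}
A \emph{$(\delta,\kappa)$-arrangement} of $J\subseteq I$ with $m$ bins is a partition of $J$ into possibly empty sets $W_1,R_1,\dots,W_m,R_m$ such that, for each $b$: $W_b\cup R_b$ is a configuration, $R_b$ has $\delta$-slack, $|W_b|\le\kappa$, and every item of $W_b$ has a coordinate of size at least $\delta$.
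\end{defn}

The analysis rests on two lemmas. The first adapts the arranged solutions of~\cite{KMS}; the selection of small items in its proof follows~\cite{BEK}.

\begin{lemma}[Arranged Solution]\label{lem:arr}
There is $Z\subseteq I$ with $\vol(Z)\le8d^2\delta\,\OPT$ such that $I\setminus Z$ has a $(\delta,d-1)$-arrangement with $\OPT$ bins.
\end{lemma}

\begin{lemma}[Decay]\label{lem:decay}
There is a constant $K'=K'(d,\delta)$ with the following property. If $J$ has a $(\delta,\kappa)$-arrangement with $m$ bins, then for every fair process and every $s>0$,
\[
\E\,\OPT(U_s\cap J)\le\big(1-(1-e^{-s})^{\kappa+1}+\delta\big)m+K'\big(1+\sqrt{s\,\OPT}\big).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:harmonic}}

In state $U$, let the rates be the solution that Algorithm~\ref{alg:one} computes for $\LP(U)$. This process is fair, since $\|x\|\le(1+\delta)\OPT(U)$. Its rings, until $U$ becomes a configuration, are distributed as the samples of the algorithm.

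Fix $s^*>0$ with $6de^{-s^*}\le\eps/3$. While $U_s\notin\cC$ we have $\vol(U_s)>1$, and so $\|x\|\le6\vol(U_s)$ by~\eqref{eq:ff}. The expected number of samples after time $s^*$ is therefore at most
\[
\int_{s^*}^\infty6e^{-s}d\,\OPT\,ds\le\frac\eps3\OPT .
\]
For $s\le s^*$, Lemmas~\ref{lem:arr} and~\ref{lem:decay}, with~\eqref{eq:ff} applied to $Z$, give
\[
\E\,\OPT(U_s)\le\big(1-(1-e^{-s})^d+17d^2\delta\big)\OPT+O\big(1+\sqrt{\OPT}\big),
\]
where the hidden constant depends on $d,\delta,s^*$. Also,
\[
\int_0^\infty\big(1-(1-e^{-s})^d\big)ds=\int_0^1\frac{1-q^d}{1-q}\,dq=H_d .
\]
Thus the expected number of samples up to time $s^*$ is at most
$(1+\delta)(H_d+17d^2\delta s^*)\OPT+O(1+\sqrt{\OPT})$.
Choose $\delta$ so that the coefficient of $\OPT$ is at most $H_d+\eps/3$, and absorb the square root into $\frac\eps3\OPT+O(1)$. Then
\begin{equation}\label{eq:harmonic}
\E[\text{bins used by Algorithm~\ref{alg:one}}]\le(H_d+\eps)\OPT+O_{d,\eps}(1).
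\end{equation}
This proves the theorem.\qed

\subsection{Arrangements and Their Decay}

\begin{proof}[Proof of Lemma~\ref{lem:arr}]
Partition $I$ into $\OPT$ configurations and let $A$ be one of them. Consider each $t\ge2$ with $v_t(A)>1-\delta$. If some $i\in A$ has $v_t(i)\ge\delta$, put one such item in $W$.

Otherwise, note that the items of $A$ with $\vol(i)>4d\,v_t(i)$ contribute at most $\vol(A)/(4d)\le\frac14$ to $v_t(A)$. The other items contribute at least $\frac12$. Take a minimal set $Z_t$ of these other items with $v_t(Z_t)\ge\delta$. Then $v_t(Z_t)\le2\delta$, and so $\vol(Z_t)\le8d\delta$.

Put $\bigcup_tZ_t\setminus W$ in $Z$. The set $R=A\setminus(W\cup Z)$ has $\delta$-slack, and $|W|\le d-1$.
\end{proof}

The proof of Lemma~\ref{lem:decay} uses the next lemma, which is proved in Section~\ref{sec:struct}. For $u\in\mathbb R^I_{\geq0}$ we write $u(S)=\sum_{i\in S}u_i$.

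\begin{lemma}[Structural Property]\label{lem:struct}
There is a constant $K=K(d,\delta)$ with the following property. Let $R_1,\dots,R_m$ be disjoint configurations with $\delta$-slack. Then $\{1,\dots,m\}$ can be partitioned into at most $K$ \emph{types}, and each type $\tau$ can be given a nonempty set $\cS_\tau$ of at most $K$ vectors in $\mathbb R^I_{\ge0}$, so that:
\begin{enumerate}
\item each $u\in\cS_\tau$ is supported on $\bigcup_{b\in\tau}R_b$, and $u(R_b)\le1$ for all $b\in\tau$;
\item $u(C)\le K$ for all $u\in\cS_\tau$ and $C\in\cC$;
\item $\OPT(Q)\le\sum_\tau\max_{u\in\cS_\tau}u(Q)+\delta m+K$ for all $Q\subseteq\bigcup_bR_b$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Apply Lemma~\ref{lem:struct} to the sets $R_b$ of the arrangement. Keep bin $b$ whenever $W_b$ meets $U_s$. What remains of $U_s\cap J$ is the union $Q$ of the sets $R_b\cap U_s$ with $W_b\cap U_s=\emptyset$. Hence
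\begin{equation}\label{eq:Xu}
\OPT(U_s\cap J)\le\sum_\tau\max_{u\in\cS_\tau}X_{\tau,u}+\delta m+K,\qquad
X_{\tau,u}=|\{b\in\tau:W_b\cap U_s\ne\emptyset\}|+u(Q).
\end{equation}

Fix $\tau$ and $u\in\cS_\tau$. For each $b\in\tau$, give the set $W_b$ the coefficient $1-u(R_b)$, and for each $i\in R_b$ give $W_b\cup\{i\}$ the coefficient $u_i$. This defines a list of sets $A$ of size at most $\kappa+1$, with coefficients $c_A\ge0$ that sum to $|\tau|$. Moreover, $X_{\tau,u}=\sum_Ac_A\one_{A\cap U_s\ne\emptyset}$. For $0\le r\le s$ put $q=q(r)=1-e^{r-s}$ and
\[
\Phi(r)=\sum_Ac_A\big(1-q^{|A\cap U_r|}\big),
\]
with $0^0=1$. Then $\Phi(s)=X_{\tau,u}$ and $\Phi(0)\le|\tau|\big(1-(1-e^{-s})^{\kappa+1}\big)$.

The drift of $\Phi$ is nonpositive. Indeed, let $a=|A\cap U_r|\ge1$. The time derivative of $1-q^a$ is $aq^{a-1}(1-q)$. A ring that removes $\ell_C$ items of $A\cap U_r$ lowers $1-q^a$ by $q^{a-\ell_C}-q^a\ge\ell_Cq^{a-1}(1-q)$, and fairness gives $\sum_Cx_C\ell_C=a$.

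A configuration $C$ meets at most $d/\delta$ of the sets $W_b$. So a ring of $C$ changes $\Phi$ by at most $d/\delta+u(C)\le d/\delta+K$. By~\eqref{eq:qv}, we get $X_{\tau,u}\le\Phi(0)+M_{\tau,u}$ with
\[
\E|M_{\tau,u}|\le(d/\delta+K)\sqrt{2s\,\OPT}.
\]
Substitute this in~\eqref{eq:Xu}, and bound the error terms by the sum of $|M_{\tau,u}|$ over the at most $K^2$ pairs $(\tau,u)$.
\end{proof}

\subsection{The Structural Property}\label{sec:struct}

\begin{proof}[Proof of Lemma~\ref{lem:struct}]
Assume $m\ge1$, and consider only items of $\bigcup_bR_b$. Let $\sigma=1/\lceil3d/\delta\rceil$ and $D=d/\sigma$. An item is \emph{large} if some coordinate exceeds $\sigma$, and \emph{small} otherwise. A configuration has at most $D$ large items.

\emph{Rounding.} Round coordinates $2,\dots,d$ of each large item up to multiples of $\delta/D$. This sorts the large items into at most $K_1=\lceil D/\delta\rceil^{d-1}$ classes. Order each class by nonincreasing $v_1$, and cut it into consecutive \emph{groups} of $g=\lceil\delta m/(3K_1)\rceil$ items, the last possibly smaller. There are at most $K_2=\lceil K_1+3K_1D/\delta\rceil$ groups. Round the first coordinate of each large item \emph{down} to the minimum in its group. Call the resulting volumes $\tilde v$, with $\tilde v=v$ on small items. The slack ensures $\tilde v(R_b)\le\one$.

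A packing of any set under $\tilde v$ yields a packing under $v$ with at most $K_1g\le\delta m/3+K_1$ extra bins. To see this, list the packed items of a class in order as $i_1,i_2,\dots$. The item $i_{r+g}$ lies in a later group than $i_r$, so $v(i_{r+g})\le\tilde v(i_r)$. Put $i_{r+g}$ in the place of $i_r$, and give $i_1,\dots,i_g$ their own bins.

\emph{Types and vectors.} The type of $b$ records $|R_b\cap G|$ for every group $G$. There are at most $(D+1)^{K_2}$ types. For a type $\tau$, let $n_{\tau,G}$ be these counts and let $R_\tau=\bigcup_{b\in\tau}R_b$. Let $h_\tau\ge0$ be $\one$ minus the rounded volume of the large items of $R_b$; this is the same for all $b\in\tau$. The set $\cS_\tau$ consists of the zero vector and the following vectors:
\begin{itemize}
\item for each $G$ with $n_{\tau,G}>0$, the vector equal to $1/n_{\tau,G}$ on $G\cap R_\tau$;
\item for each $t$ with $h_{\tau,t}>0$, the vector equal to $v_t(i)/h_{\tau,t}$ on the small items $i\in R_\tau$.
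\end{itemize}
All other entries are zero. Property~1 holds. Note that if some $h_{\tau,t}=0$, then $R_\tau$ has no small items.

\emph{Removing heavy configurations.} Let $K_3=3(K_2+d)/\delta$ and start with $X=\emptyset$. While some vector $u$ and some $C\in\cC$ satisfy $u(C\setminus X)>K_3$, add $C$ to $X$. Each step lowers $\sum_uu(I\setminus X)$ by more than $K_3$, and this sum is initially at most $(K_2+d)m$. Hence $\OPT(X)\le\delta m/3$. Now set all vectors to zero on $X$. Property~1 is preserved and Property~2 holds with the bound $K_3$.

\emph{Packing $Q$.} For each $\tau$, open $N_\tau=\lceil\max_{u\in\cS_\tau}u(Q)\rceil\le|\tau|$ bins for the items of $(Q\cap R_\tau)\setminus X$. At most $N_\tau n_{\tau,G}$ of these items lie in group $G$, so we can place at most $n_{\tau,G}$ of them in each bin. Under $\tilde v$, this leaves room $h_\tau$ in every bin. The small items have total volume at most $N_\tau h_\tau$, so they fit fractionally when spread evenly.

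The polytope of such fractional assignments has one equation per small item and $dN_\tau$ capacity constraints. A vertex of it therefore splits at most $dN_\tau$ items. Remove the split items of all types, at most $dm$ in total, and pack them $1/\sigma$ to a bin. This takes at most $\delta m/3+1$ bins. Adding the bins for $X$ and those needed to return from $\tilde v$ to $v$ gives Property~3, for a suitable $K$.
\end{proof}

\section{Improved Asymptotic Approximation for Large $d$}\label{sec:large}

The main work is the following guarantee for Algorithm~\ref{alg:cap}.

\begin{lemma}\label{lem:cap}
For all sufficiently large $k$, Algorithm~\ref{alg:cap} selects at most $(\ln k-\ln L+13)z$ sets in expectation.
\end{lemma}

Since $\ln L\ge\frac29\ln\ln\ln k$ and $\frac29>\frac15$, Lemma~\ref{lem:cap} implies Theorem~\ref{thm:setcover}. We prove the lemma in Section~\ref{sec:cap} and deduce Theorem~\ref{thm:large} in Section~\ref{sec:ratio}.

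\subsection{The Analysis of \textsf{Sample\&Cap}}\label{sec:cap}

Let $\lambda=\ln(k/L)$, and let every $T\in\cF$ ring at rate $x_T$ during $[0,\lambda]$. The cap steps of iteration $\ell$ take place at time $\ln(k/\ell)$, and its samples are the rings between then and time $\ln(k/(\ell-1))$. The expected number of samples is $\lambda z$. At all times,
\begin{equation}\label{eq:cap}
|S\cap U_s|\le ke^{-s}\qquad\text{for all }S\in\cF .
\end{equation}

Give each element $e$ a \emph{weight} $\xi_e$, equal to $e^s/k$ while $e\in U_s$. If a ring removes $e$ from $U$, its weight drops to $0$ for good. If a cap step removes $e$ from $U$, its weight is \emph{frozen} at its current value for good. Cap steps thus change no weight, and by~\eqref{eq:exact} each $\xi_e$ is a martingale. Let
\[
a(S)=\sum_{e\in S\cap U}\xi_e .
\]
Then $a(S)\le1$ by~\eqref{eq:cap}. Between cap steps, $a(S)$ has zero drift.

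Each cap step freezes a total weight of exactly $1$. The expected total weight is always $|E|/k$, and $|E|=\sum_Sx_S|S|\le kz$. Hence \emph{the expected number of cap steps is at most $z$}.

It remains to bound the last line of the algorithm. Set
\[
j=\lceil LH_L\rceil,\qquad n=j^3,\qquad B=1+j(4j)^{2j}.
\]
Then $n\ln B=O(L^4\ln^5L)=o(\ln\ln k)$, so $B^n\le\lambda$ for large $k$. We will prove the following.

\begin{lemma}\label{lem:frac}
The set $U_\lambda$ has a fractional cover by $\cF$ of expected value at most $12Lz/j$.
\end{lemma}

By~\eqref{eq:cap}, every set has at most $L$ elements in $U_\lambda$. By Lemma~\ref{lem:greedy}, the greedy algorithm then selects at most $12LH_Lz/j\le12z$ sets in expectation. The total is at most $(\lambda+1+12)z$, which proves Lemma~\ref{lem:cap}.

\subsubsection{A Time with Few Close Pairs}

Define the \emph{codegree} $w(e,f)=\sum_{S\supseteq\{e,f\}}x_S$. Given $\theta\in(0,1)$, call $e$ and $f$ \emph{close} if $w(e,f)>\theta$. Since $w(e,e)=1$, each element is close to itself. With sums over ordered pairs, including equal pairs, put
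\[
V(s)=\E\sum_{e,f\in U_s}w(e,f)^2\xi_e\xi_f,\qquad
F_\theta(s)=\E\sum_{\substack{e,f\in U_s\\ \text{close}}}w(e,f)\xi_e\xi_f .
\]

\begin{lemma}\label{lem:quiet}
There are deterministic $\theta\in(0,1)$ and $s_0\in[0,\lambda]$ such that $(\lambda-s_0)\theta=1/(B-1)$ and $F_\theta(s_0)\le2z/n$.
\end{lemma}

\begin{proof}
For $e,f\in U$, the product $\xi_e\xi_f$ grows at relative rate $2$ and is set to zero at rate $2-w(e,f)$. So its drift is $w(e,f)\xi_e\xi_f$. Consider
\[
\Gamma=\sum_Sx_S\big(2a(S)-a(S)^2\big)\in[0,z].
\]
Since $\sum_Sx_Sa(S)^2=\sum_{e,f\in U}w(e,f)\xi_e\xi_f$, the expected drift of $\Gamma$ is $-V(s)$. Cap steps cannot increase $\Gamma$, because $2a-a^2$ is increasing on $[0,1]$. Therefore $\int_0^\lambda V\le z$.

It follows that $\int V\le z/n$ over one of the intervals $[\lambda-B^{i+1},\lambda-B^i]$ with $0\le i<n$. Write this interval as $[s_0-1/\theta,s_0]$. Then $(\lambda-s_0)\theta=1/(B-1)$.

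For $s$ in the interval, we have $F_\theta(s)\le V(s)/\theta$. The drift computed above, and the fact that cap steps only delete terms of $F_\theta$, give $F_\theta(s_0)\le F_\theta(s)+\int_s^{s_0}V$. Averaging over $s$ yields
\[
F_\theta(s_0)\le2\int_{s_0-1/\theta}^{s_0}V\le\frac{2z}n .\qedhere
\]
\end{proof}

Fix this $\theta$ and $s_0$. From now on we consider only times $s\in[s_0,\lambda]$.

\subsubsection{Reweighting the Sets}

For each $S\in\cF$, let $\hat S$ consist of $S\cap U_{s_0}$ and one dummy element. The dummy has constant weight, equal to the value of $1-a(S)$ at time $s_0$. It belongs neither to $U$ nor to any set of $\cF$, and it is close to nothing, not even to itself. The total weight $\xi(\hat S)$ equals $1$ at time $s_0$.

\begin{lemma}\label{lem:moment}
For all $s\in[s_0,\lambda]$ and integers $r\ge0$, we have $\E\,\xi(\hat S)^r\le4\cdot2^rr!$.
\end{lemma}

\begin{proof}
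Write $a=a(S)$ and $\xi(\hat S)=\phi+a$, so that $\phi$ is the dummy weight plus the frozen weight. Consider $e^{\phi/2}(1+a)$. At time $s_0$ we have $\phi=1-a$, and its value is at most $2$. Its drift between cap steps is zero. A cap step moves weight from $a$ to $\phi$. This does not increase the expression, as $\ln(1+a)$ has slope at least $\frac12$ on $[0,1]$. Hence $\E e^{\phi/2}\le2$ and $\E e^{\xi(\hat S)/2}\le2\sqrt e<4$. Now use $y^r\le2^rr!\,e^{y/2}$ for $y\geq 0$.
\end{proof}

A tuple is \emph{scattered} if no two of its positions hold close elements. In particular, only the dummy can occur twice in a scattered tuple. For $e\in S\cap U_{s_0}$ define
\[
G_S=\sum_{\substack{(f_1,\dots,f_j)\in\hat S^j\\ \text{scattered}}}\ \prod_{i=1}^j\xi_{f_i},\qquad
G_{S,e}=\sum_{\substack{(f_2,\dots,f_j)\in\hat S^{j-1}\\ (e,f_2,\dots,f_j)\text{ scattered}}}\ \prod_{i=2}^j\xi_{f_i},\qquad
Y_e=\sum_{S\ni e}x_SG_{S,e}.
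\]
Counting the tuples in which $e$ occurs gives
\begin{equation}\label{eq:sym}
G_S\ge j\,\xi_e\,G_{S,e}.
\end{equation}

Consider a monomial of $G_S$ or $G_{S,e}$, and let $A$ be the set of its entries that lie in $U$. The monomial grows at relative rate $|A|$. It is set to zero at rate $\sum_{T\cap A\ne\emptyset}x_T$, and since no two elements of $A$ are close,
\begin{equation}\label{eq:kill}
|A|-j^2\theta\le\sum_{T\cap A\ne\emptyset}x_T\le|A| .
\end{equation}
So the drift of $G_S$ is at most $j^2\theta G_S$. As $G_S\le1$ at time $s_0$, we obtain
\begin{equation}\label{eq:cost}
\E G_S(\lambda)\le e^{j^2\theta(\lambda-s_0)}=e^{j^2/(B-1)}\le2 .
\end{equation}

Next we show that $Y_e$ is rarely much smaller than $1$. Let $\psi(y)=\max\{0,1-y\}^2$ and
\[
\Psi=\sum_{e\in U}\xi_e\,\psi(Y_e).
\]

\begin{lemma}\label{lem:psi}
$\E\Psi(\lambda)\le2z/j$.
\end{lemma}

\begin{proof}
At time $s_0$ we have $G_{S,e}\le1$, and so $\psi(Y_e)\le1-Y_e=\sum_{S\ni e}x_S(1-G_{S,e})$. The sum $\sum_{e\in S\cap U}\xi_e(1-G_{S,e})$ is at most the total weight of the tuples in $\hat S^j$ that are not scattered. By a union bound over pairs of positions, this is at most $\binom j2\sum\xi_e\xi_f$, where the sum is over close $e,f\in S\cap U$. Multiplying by $x_S$ and summing over $S$ gives
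\begin{equation}\label{eq:psi0}
\E\Psi(s_0)\le\binom j2F_\theta(s_0)\le\frac{j^2z}n=\frac zj .
\end{equation}

Cap steps only delete terms of $\Psi$, so it remains to bound the drift. Fix $e\in U$, and let $D_T\ge0$ be the decrease of $Y_e$ if $T$ rings. In the drift of $\xi_e\psi(Y_e)$, the growth of $\xi_e$ cancels the contribution of the sets $T\ni e$. The rest is
\[
\xi_e\Big(\psi'(Y_e)\,\partial_sY_e+\sum_{T\not\ni e}x_T\big(\psi(Y_e-D_T)-\psi(Y_e)\big)\Big).
\]
We have $\psi(y-D)-\psi(y)\le-\psi'(y)D+D^2$ and $\psi'\le0$. The upper bound in~\eqref{eq:kill} gives $\partial_sY_e\ge\sum_Tx_TD_T$. Hence the drift of $\xi_e\psi(Y_e)$ is at most $\xi_e\sum_Tx_TD_T^2$.

Let $b_{S,T}$ be the total weight of the elements of $S\cap T\cap U$ that are not close to $e$. Every monomial of $G_{S,e}$ that is set to zero by $T$ contains such an element. So
\[
D_T\le j\sum_{S\ni e}x_S\,b_{S,T}\,\xi(\hat S)^{j-2}.
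\]
Moreover,
\[
\sum_{S\ni e}x_Sb_{S,T}=\sum_{\substack{f\in T\cap U\\ w(e,f)\le\theta}}w(e,f)\xi_f\le\theta\,a(T)\le\theta,
\qquad\sum_Tx_Tb_{S,T}\le a(S)\le1 .
\]
By the Cauchy--Schwarz inequality,
\[
\sum_Tx_TD_T^2\le j^2\theta\sum_Tx_T\sum_{S\ni e}x_Sb_{S,T}\,\xi(\hat S)^{2j-4}\le j^2\theta\sum_{S\ni e}x_S\,\xi(\hat S)^{2j-4}.
\]
Multiply by $\xi_e$, sum over $e\in U$, and use $a(S)\le1$ once more. The drift of $\Psi$ is then at most $j^2\theta\sum_Sx_S\xi(\hat S)^{2j-4}$. By Lemma~\ref{lem:moment}, its expectation is at most $(4j)^{2j}\theta z$. Integrating over $[s_0,\lambda]$ adds at most $(4j)^{2j}z/(B-1)=z/j$ to~\eqref{eq:psi0}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frac}]
At time $\lambda$, every $e\in U$ has $\xi_e=1/L$. Give each set $S$ the fractional value $\frac{2L}jx_SG_S$. By~\eqref{eq:sym}, this covers each $e\in U$ to the extent of at least $2Y_e$. By~\eqref{eq:cost}, the expected cost is at most $4Lz/j$.

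An element $e\in U$ with $Y_e<\frac12$ contributes more than $1/(4L)$ to $\Psi$. Cover each such element with one further set. By Lemma~\ref{lem:psi}, this costs at most $8Lz/j$ in expectation.
\end{proof}

\subsection{Asymptotic Approximation Ratio}\label{sec:ratio}

The items that are not huge can be given slack at a cost much smaller than $d$.

\begin{lemma}\label{lem:split}
A configuration without huge items can be partitioned into at most $8\sqrt d$ parts, each of volume at most $\frac34$ in every coordinate.
\end{lemma}

\begin{proof}
Assign the items independently and uniformly to $r=\lceil\sqrt d\,\rceil$ parts. Call a pair $(A,t)$ of a part and a coordinate \emph{overloaded} if $v_t(A)>\frac34$. For such a pair,
\[
\sum_{i\ne i'\in A}v_t(i)v_t(i')\ge v_t(A)^2-\tfrac12v_t(A)>\tfrac3{16}.
\]
The left side has expectation at most $1/r^2$. So some assignment has at most $\frac{16}3d/r\le\frac{16}3\sqrt d$ overloaded pairs.

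Given an overloaded pair $(A,t)$, split off a minimal subset of $A$ with $t$-volume at least $\frac14$. Both pieces have $t$-volume at most $\frac34$. In any other coordinate, at most one piece is overloaded, and only if $A$ was. Thus each split lowers the number of overloaded pairs, and we end with at most $r+\frac{16}3\sqrt d\le8\sqrt d$ parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Lemma~\ref{lem:cap}, the second line of Algorithm~\ref{alg:vbp} covers all huge items with at most $(1+1/d)(\ln d-\ln L+13)\OPT$ bins in expectation.

The samples alone, without the cap steps, form a fair process with constant rates $x$, run until time $\lambda=\ln(d/L)$. By Lemma~\ref{lem:split}, the set $J=I\setminus E$ has a $(1/d,0)$-arrangement with at most $8\sqrt d\,\OPT$ bins. The items $I'$ left for the third line lie in $J$ and are in no sample. Lemma~\ref{lem:decay} therefore gives
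\[
\E\,\OPT(I')\le\frac{8(L+1)}{\sqrt d}\OPT+O_d\big(1+\sqrt{\OPT}\big).
\]
By~\eqref{eq:harmonic} with $\eps=1$, the third line uses at most $(H_d+1)\,\E\,\OPT(I')+O_d(1)$ bins in expectation. For large $d$, the expected total is at most $(\ln d-\ln L+14)\OPT+O_d(1)$. Finally, $\ln L\ge\frac29\ln\ln\ln d>\frac15\ln\ln\ln d+15$ when $d$ is large enough.
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

In a set system, the \emph{frequency} of an element is the number of sets that contain it. Two distinct elements are \emph{adjacent} if they lie in a common set, and a \emph{clique} is a set of pairwise adjacent elements. The reduction has two steps.

\begin{lemma}[Hard Set Systems]\label{lem:system}
For every sufficiently large integer $\lambda$ there are integers $M=\lambda^{O(1)}$ and $k=e^\lambda\lambda^{O(1)}$ for which the following problem is NP-hard. We are given an integer $m$ and a set system with sets of size at most $k$, frequencies at most $M^2$, and pairwise intersections of size at most $4M$. We must distinguish between two cases:
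\begin{itemize}
\item[] \textnormal{(Yes)} some $m$ sets cover all elements;
\item[] \textnormal{(No)} every family of at most $(\lambda-3)m$ sets leaves more than $4M^5\lambda m$ elements uncovered.
\end{itemize}
We may assume that $m$ exceeds any given constant.
\end{lemma}

\begin{lemma}[Embedding]\label{lem:embed}
Fix $k,\Delta\ge2$. Given a set system on $E$ with sets of size at most $k$ and frequencies at most $\Delta$, one can compute in polynomial time a map $v:E\to(0,1]^{d_0}$, with $d_0=O(k\Delta^3\log(k\Delta))$, under which every set is a configuration and every configuration is a clique.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:hard}}

Apply Lemma~\ref{lem:embed} with $\Delta=M^2$ to the systems of Lemma~\ref{lem:system}. The dimension is at most $e^\lambda\lambda^c$ for an absolute constant $c$. Given a large $d$, take $\lambda=\lfloor\ln d-c\ln\ln d\rfloor$. Then $e^\lambda\lambda^c\le d$, and we reach dimension $d$ by repeating a coordinate. In the Yes case, $\OPT\le m$.

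We claim that a clique $A$ with $|A|>4M^5$ lies inside one set. The at most $M^2$ sets through one element of $A$ cover $A$, so some set $S$ has $|A\cap S|>4M^3$. If there were $f\in A\setminus S$, then the at most $M^2$ sets through $f$ would cover $A\cap S$. Each of them meets $S$ in at most $4M$ elements, a contradiction.

Hence a packing into at most $(\lambda-3)m$ bins yields at most that many sets which cover all but $4M^5\lambda m$ elements. In the No case, therefore, $\OPT>(\lambda-3)m$.

Take $c_0=c+1$, so that $\ln d-c_0\ln\ln d<\lambda-3$ for large $d$. An asymptotic approximation with this ratio uses at most $(\lambda-3)m$ bins in the Yes case, once $m$ is large. It thus distinguishes the two cases. A randomized one does so with one-sided error.\qed

\subsection{The Embedding}

The proof refines the coloring approach of~\cite{San} by using cover-free families~\cite{KS}. A similar use of few linear orders goes back to work on the dimension of partial orders of bounded degree~\cite{FK}.

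\begin{proof}[Proof of Lemma~\ref{lem:embed}]
The adjacency graph has maximum degree less than $k\Delta$. Greedily compute a proper coloring $\alpha$ with $k\Delta$ colors. Also compute a coloring $\beta$ with $B=(k\Delta)^2$ colors in which distinct elements at distance at most $2$ get distinct colors.

We need a family $\mathcal P$ of sets of $\beta$-colors such that, for any color and any $\Delta$ or fewer other colors, some member contains the former and none of the latter. A random set of density $1/(\Delta+1)$ meets one such requirement with probability at least $1/(e(\Delta+1))$. It suffices to meet $B^{\Delta+1}$ requirements. So a family of size $O(\Delta^2\log B)$ exists, and it can be found in constant time.

Fix a linear order on $E$. Create one coordinate for each $\alpha$-color $c$, each $P\in\mathcal P$, and each of the two directions of the order. This gives $O(k\Delta^3\log(k\Delta))$ coordinates. To define such a coordinate $t$, list $X=\{e:\alpha(e)=c,\ \beta(e)\in P\}$ in the chosen direction as $e_1,e_2,\dots$. For $f\notin X$, let $i(f)$ be the largest index of a neighbor of $f$ in $X$, or $0$ if there is none. Set
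\[
v_t(e_i)=1-(2k)^{-i},\qquad v_t(f)=\frac1k(2k)^{-i(f)} .
\]
These numbers have polynomially many bits.

A set $S$ of the system contains at most one element of $X$. If it contains none, then $v_t(S)\le1$ since $|S|\le k$. If it contains $e_i$, then its other elements have $i(f)\ge i$, and again $v_t(S)\le1$. So $S$ is a configuration.

Now let $e\ne f$ be nonadjacent, and let $c=\alpha(e)$. The element $f$ has at most $\Delta$ neighbors of $\alpha$-color $c$, and their $\beta$-colors are distinct. Choose $P$ that contains $\beta(e)$ and excludes all of these colors other than $\beta(e)$. Then $e\in X$, and $f$ has at most one neighbor in $X$.

If $f\in X$, both elements have volume above $\frac12$ in this coordinate. Otherwise, in one of the two directions we have $e=e_i$ with $i>i(f)$. Then $v_t(f)\ge2(2k)^{-i}$, so $v_t(e)+v_t(f)>1$. In both cases, no configuration contains $e$ and $f$.
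\end{proof}

\subsection{The Hard Set Systems}

A {\sc Label Cover} instance is a bipartite graph with sides $P$ and $Q$, label sets $\Sigma$ and $\Sigma'$, and a map $\pi_{pq}:\Sigma\to\Sigma'$ for each edge $pq$. A labeling $\sigma$ satisfies $pq$ if $\pi_{pq}(\sigma(p))=\sigma(q)$. We use the following form of the PCP and parallel repetition theorems.

\begin{thm}[\cite{ALMSS,Raz}; see \cite{Fei}]\label{thm:lc}
For every $\gamma\in(0,\frac12)$ there is an integer $2\le M\le\gamma^{-O(1)}$ for which the following is NP-hard. Given a biregular instance whose degrees and label sets have size at most $M$, distinguish between the case that some labeling satisfies all edges and the case that every labeling satisfies at most a $\gamma$ fraction of them.
\end{thm}

Our gadget is a partition system in the sense of Feige~\cite{Fei}, sparsified at random as in Trevisan~\cite{Tre}. Taking many copies of each set keeps the intersections small.

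\begin{proof}[Proof of Lemma~\ref{lem:system}]
Apply Theorem~\ref{thm:lc} with $\gamma=\lambda^{-8}$. Taking disjoint copies of the instance, we may assume that $|P|$ is as large as we like. Set
\[
\ell=\lceil16\lambda^2M^6e^\lambda\rceil,\qquad N=\ell^2,\qquad k=2\ell M,\qquad m=N|P| .
\]
The sets are indexed by triples $(p,a,i)\in P\times\Sigma\times\{1,\dots,N\}$. Such a set is \emph{local} to $q\in Q$ if $pq$ is an edge. At most $M^2N$ sets are local to each $q$.

\emph{The gadget.} A \emph{random element} for $q$ is given by the following independent uniform choices: a neighbor $\phi(b)$ of $q$ for each $b\in\Sigma'$, and an index $\iota(p,a)\in\{1,\dots,N\}$ for each neighbor $p$ of $q$ and each $a\in\Sigma$. The element lies in the local set $(p,a,i)$ if and only if
\[
\phi(\pi_{pq}(a))=p\quad\text{and}\quad\iota(p,a)=i .
\]
It lies in no other sets, so its frequency is at most $M^2$. It lies in a given set with probability at most $1/N$, and in two given sets with probability at most $1/N^2$. For a family $\cY$ of sets, let $\mu_q(\cY)$ be the probability that it lies in no member of $\cY$.

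Draw $N\ell$ independent random elements for $q$. With positive probability, all of the following hold.
\begin{enumerate}
\item[(a)] Every local set contains at most $2\ell$ of them. By the Chernoff bound, this fails with probability at most $M^2Ne^{-\ell/3}$.
\item[(b)] Any two local sets share at most $4$ of them. This fails with probability at most $(M^2N)^2(\ell/N)^5=M^4/\ell$.
\item[(c)] Every family $\cY$ with $\mu_q(\cY)\ge e^{-\lambda}$ leaves at least $\frac12N\ell e^{-\lambda}$ of them uncovered. Only local sets matter, so this fails with probability at most $2^{M^2N}\exp(-N\ell e^{-\lambda}/8)$.
\end{enumerate}
The three probabilities sum to less than $1$ for large $\lambda$. A gadget has constant size, so exhaustive search finds one with these properties. The ground set is the disjoint union of the gadgets over $q\in Q$. Each set is local to at most $M$ vertices. Thus sets have size at most $k$ and pairwise intersections of size at most $4M$.

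\emph{Completeness.} If $\sigma$ satisfies all edges, take the $m$ sets $(p,\sigma(p),i)$. An element for $q$ is covered by the one with $p=\phi(\sigma(q))$ and $i=\iota(p,\sigma(p))$.

\emph{Soundness.} Suppose that no labeling satisfies more than a $\gamma$ fraction of the edges, and let $|\cY|\le(\lambda-3)m$. Let $y_{p,a}$ be the fraction of indices $i$ with $(p,a,i)\in\cY$, and let $y_p=\sum_ay_{p,a}$. For uniform $p$ we have $\E_p\,y_p\le\lambda-3$. With $p\sim q$ denoting a uniform neighbor of $q$, put
\[
r_{q,b}=\E_{p\sim q}\min\Big\{1,\sum_{a:\,\pi_{pq}(a)=b}y_{p,a}\Big\},\qquad r_q=\max_br_{q,b}.
\]
For $b\in\Sigma'$, consider the event that a random element for $q$ lies in some $(p,a,i)\in\cY$ with $\pi_{pq}(a)=b$. Its probability is at most $r_{q,b}$. For different $b$ these events depend on disjoint sets of choices. Hence
\begin{equation}\label{eq:mu}
\mu_q(\cY)\ge\prod_b(1-r_{q,b}).
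\end{equation}
By biregularity, $\E_q\sum_br_{q,b}\le\lambda-3$. By Markov's inequality, at least a $2/\lambda$ fraction of the vertices $q$ have $\sum_br_{q,b}\le\lambda-1$.

Next we bound $r_q$. Label each $q$ by a maximizer of $r_{q,b}$. Label each $p$ with $y_p\le\lambda^4$ at random, choosing each $a$ with probability at least $y_{p,a}/\lambda^4$, and label the other vertices arbitrarily. The expected fraction of satisfied edges is at least $\lambda^{-4}\big(\E_qr_q-\Pr_p(y_p>\lambda^4)\big)$. Therefore
\[
\E_qr_q\le\lambda^4\gamma+\lambda^{-3}\le2\lambda^{-3},
\]
and at most a $2/\lambda^2\le1/\lambda$ fraction of the vertices $q$ have $r_q>1/\lambda$.

So at least $|Q|/\lambda$ vertices $q$ satisfy both $\sum_br_{q,b}\le\lambda-1$ and $r_q\le1/\lambda$. For these, \eqref{eq:mu} and the inequality $1-r\ge e^{-r/(1-r)}$ give $\mu_q(\cY)\ge e^{-\lambda}$. By~(c) and $|Q|\ge|P|/M$, the number of uncovered elements is at least
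\[
\frac{|P|}{M\lambda}\cdot\frac12N\ell e^{-\lambda}\ge8M^5\lambda m .\qedhere
\]
\end{proof}

\section{Discussion}\label{sec:disc}

Let $\rho(d)$ be the infimum of the ratios of randomized asymptotic approximations for $d$VBP. Unless $\mathsf{RP}=\mathsf{NP}$, our results give, for all large $d$,
\[
\tfrac15\ln\ln\ln d\ \le\ \ln d-\rho(d)\ \le\ c_0\ln\ln d .
\]
The order of the middle term remains open. By Theorem~\ref{thm:setcover} and~\cite{Tre}, the same gap now holds for unweighted {\sc $k$-Set Cover}. The proof of Theorem~\ref{thm:large} uses the vector structure only for items that are not huge, so one could try to narrow the gap by exploiting the structure of the huge items. We have not optimized the constant $\frac15$, and the theorem takes effect only for extremely large $d$. For moderate $d$, the relevant bound is $H_d$.

For $d=2$, the matching phase of~\cite{KMS} improves $H_2=\frac32$ to $\frac43$. It would be interesting to know whether a similar phase improves $H_d$ for every $d$, and whether $\frac43$ can be beaten. We also do not know whether Theorem~\ref{thm:setcover} extends to sets with costs.

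\end{document}
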